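\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{definition}{Definition}
\newtheorem{Th}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem{Cor}{Corollary}
\newtheorem{req}{Remark}
\newcommand\Z{{\mathbb Z}}
\newcommand\R{{\mathbb R}}
\newcommand\T{{\mathbb T}}
\newcommand\A{{\mathsf A}}
\newcommand\B{{\mathsf B}}
\newcommand\bt{{\mathbf t}}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Stability and Instability of Sturmian Schr\"odinger Operators under Smooth Perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The singular continuous spectrum and anomalous transport of Sturmian Schr\"odinger operators are derived from the trace map. This map no longer exists once a smooth function is added to the step function that defines the potential. We show that the effect of such a perturbation is governed by a reflection symmetry and by one exponent. For frequencies of bounded type and $1<r\le2$, an energy at which the density of states has dimension larger than $1/r$ survives all small even $C^r$ perturbations, with the same scaling and the same transport exponent. The threshold $1/r$ is sharp. In particular, all but a small fraction of the states of the weakly coupled Fibonacci Hamiltonian remain critical. On the other hand, every sufficiently small nonzero multiple of a $C^1$ function that is not even produces Anderson localization in part of the spectrum. For a generic function, all but a small fraction of the states become localized.
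\end{abstract}

\section{Introduction}

Let $H$ be a Schr\"odinger operator on $\ell^2(\Z)$ and consider the evolution
$$\psi(t)=e^{-itH}\psi(0)$$
of a localized wavepacket. The packet spreads linearly in time if the potential is periodic, and it stays confined if the potential is random. Quasicrystals are expected to behave in an intermediate way, called critical: the spectrum is singular continuous and the packet spreads like a fractional power of time. The standard models are the Sturmian potentials, and above all the Fibonacci potential introduced in \cite{KKT,OPRSS}.

For these models the picture has largely been confirmed. The spectrum is a Cantor set of measure zero \cite{Su,BIST} and it is purely singular continuous \cite{DKL}. Damanik and Tcheremchantsev \cite{DT} proved that transport in the strongly coupled Fibonacci model is slower than ballistic. Marin \cite{Mar} extended this to almost every frequency, and sharp large coupling results followed in \cite{DGLQ,Cao}. For the golden mean, Damanik, Gorodetski and Yessen \cite{DGY} expressed the main spectral and transport exponents through the dynamics of the trace map, at every coupling.

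All these works use an exact recursion between finitely many transfer matrices. Such a recursion persists for locally constant modifications of the potential \cite{DL}. It is lost if one adds an arbitrarily weak cosine of the same frequency. The renormalization picture of \cite{KKT,OPRSS} raises the question of whether the exponents of the trace map belong to a solvable model only, or to a universality class. There is reason for doubt: discontinuous potentials that are strictly monotone on a period are localized at all couplings \cite{JK,JK2}.

The purpose of this paper is to answer this question for smooth perturbations. The answer agrees with a scaling argument of Harris--Luck type \cite{Luck}; see \cite{GM} for a rigorous result of that type in the Ising model. Suppose that the density of states has local dimension $d$ at some energy. Then the levels of a block of length $\ell$ are about $\ell^{-1/d}$ apart. Two blocks with the same Sturmian word have phases that differ by about $1/\ell$. A smooth perturbation therefore detunes them by about $1/\ell$, which exceeds the level spacing when $d<1$, and one expects localization. If the perturbation respects the reflection symmetry of the Sturmian potential, this first order term cancels. For a $C^r$ perturbation with $1<r\le 2$ the remainder has size $\ell^{-r}$, which is negligible when $d>1/r$.

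To prove stability we renormalize pairs of matrix valued functions, in the spirit of \cite{AK}, along a hierarchy of palindromes. Reversible pairs were used for the almost Mathieu operator in \cite{Koch}. Three observations make the scheme converge here. First, for an even potential the linear dependence on the phase can be removed by a conjugation. Second, the growth of the remainder is measured exactly by the $\ell^2$ norms of solutions, the quantities of Jitomirskaya and Last \cite{JL}. Third, the size of the jump of the potential fixes the invariant surface of the trace map to which the renormalization converges. We also need hyperbolicity of the trace map. It is known for the golden mean \cite{Cas,Can}, and invariant cone fields for Sturmian trace maps are studied in \cite{Cone}. We include a short proof of what we use.

To prove localization we show that a perturbation which is not even acts, in suitable energy windows, like a monotone one. We then adapt the eigenvalue counting idea of Jitomirskaya and Kachkovskiy \cite{JK}.

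The model and the results are stated in Section 2. Section 3 contains the proof of the stability theorem. Section 4 shows by a counter-example that its threshold is sharp, and Section 5 treats perturbations that are not even.

\section{Model and Statements}

Let $\beta\in(0,1)$ be irrational, let $\lambda>0$, and let $I=[-\beta/2,\beta/2)\subset\T=\R/\Z$. For a real continuous function $g$ on $\T$ and a phase $x\in\T$, we study
\begin{equation}\label{defH}
[H_{g,x}\psi](n)=\psi(n+1)+\psi(n-1)+V(n)\psi(n),\quad V(n)=(\lambda\chi_I+g)(x+n\beta).
\end{equation}
The Sturmian operator corresponds to $g=0$. The interval $I$ is centered at $0$, so the perturbation respects the reflection symmetry exactly when $g$ is even. The frequency is of \emph{bounded type} if $\operatorname{dist}(n\beta,\Z)\ge\kappa/|n|$ for some $\kappa>0$ and all $n\neq0$. For $1<r\le2$ we put
$$\|g\|_r=\|g\|_\infty+\|g'\|_\infty+[g']_{r-1},$$
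where $[\,\cdot\,]_{r-1}$ is the H\"older seminorm of exponent $r-1$.

Let $\mu_{g,x}$ be the spectral measure of $\delta_0$ and let $\nu_g=\int\mu_{g,x}\,dx$ be the density of states. Its distribution function is $N_g$, its support is the spectrum $\Sigma_g$, and $L_g$ is the Lyapunov exponent. We drop the index $g$ when $g=0$. We write $\nu_g(E,t)=\nu_g([E-t,E+t])$. The \emph{local dimension} of $\nu_g$ at $E$ is the limit of $\log\nu_g(E,t)/\log t$ as $t\to0$, when it exists. Transport is measured by the probabilities
$$a(n,T)=\frac2T\int_0^\infty e^{-2t/T}|\langle e^{-itH_{g,x}}\delta_0,\delta_n\rangle|^2\,dt .$$

Our main result is the following.

\begin{Th}\label{main}
Let $\beta$ be of bounded type, $1<r\le2$, $d>1/r$ and $\Lambda\ge1$. Put
$$K=\{E\in\Sigma:\ \nu(E,t)\le\Lambda t^d\text{ for all }t>0\}.$$
There are $\varepsilon_0,C>0$ such that, for every even $g$ with $\|g\|_r\le\varepsilon_0$, there is a map $\Phi:K\to\Sigma_g$ with the following properties.

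(i) For all $E\in K$ and $t>0$,
$$N_g(\Phi(E))=N(E),\qquad C^{-1}\nu(E,t)\le\nu_g(\Phi(E),t)\le C\nu(E,t).$$

(ii) The set $\Phi(K)$ is Borel and $\nu_g(\Phi(K))=\nu(K)$. On this set $L_g=0$, and for every $x$ the spectral measures of $H_{g,x}$ are purely singular continuous.

(iii) Let $S\subset\Phi(K)$ be a Borel set on which $\nu_g$ has local dimension $\alpha$. For every $x$ and every $\eta>0$,
$$\liminf_{T\to\infty}\sum_{T^{\alpha-\eta}\le|n|\le T^{\alpha+\eta}}a(n,T)\ \ge\ \mu_{g,x}(S).$$
\end{Th}

For the golden mean, it is proved in \cite{DGY} that $\nu$ has the same local dimension $d_\lambda\in(0,1)$ at $\nu$-almost every energy. Moreover $d_\lambda\to1$ as $\lambda\to0$ and $d_\lambda\to0$ as $\lambda\to\infty$.

\begin{Cor}\label{cor}
Let $\beta=(\sqrt5-1)/2$, $1<r\le2$ and $d_\lambda>1/r$. For every $\delta>0$ there is $\varepsilon_0>0$ such that the following holds for all even $g$ with $\|g\|_r\le\varepsilon_0$. On a Borel set $S$ with $\nu_g(S)>1-\delta$, the Lyapunov exponent vanishes, the spectral measures are singular continuous, and $\nu_g$ has local dimension $d_\lambda$. For every $\eta>0$,
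$$\liminf_{T\to\infty}\int_\T\ \sum_{T^{d_\lambda-\eta}\le|n|\le T^{d_\lambda+\eta}}a(n,T)\,dx>1-\delta .$$
\end{Cor}

\begin{proof}
Take $d\in(1/r,d_\lambda)$. Then $\nu(K)>1-\delta$ for large $\Lambda$. Let $S$ be the part of $\Phi(K)$ where $\nu_g$ has local dimension $d_\lambda$. Since $N$ and $N_g$ carry $\nu$ and $\nu_g$ to Lebesgue measure, (i) gives $\nu_g(S)=\nu(K)$. Now use (ii), (iii) and Fatou's lemma.
\end{proof}

\begin{req}
The corollary holds at weak coupling for every $\beta$ with an eventually periodic continued fraction. Indeed, $\nu$ is then exact dimensional and its dimension tends to $1$ as $\lambda\to0$ \cite{Mei}.
\end{req}

The threshold $1/r$ cannot be lowered.

\begin{Th}\label{sharp}
Let $\beta$ be of bounded type and $1<r\le2$. Suppose that $\nu$ has local dimension $d<1/r$ at $E$. Then there are even functions $g_n$ with $\|g_n\|_r\to0$ and
$$\inf_{E'\in\R}\ \sup_{0<t<1}\left|\log\frac{\nu_{g_n}(E',t)}{\nu(E,t)}\right|\longrightarrow\infty .$$
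\end{Th}

Without the symmetry there is no threshold, and weak perturbations localize at every coupling $\lambda$.

\begin{Th}\label{loc}
Let $\beta$ be of bounded type. To each $g\in C^1(\T)$ one can associate a closed set $\mathcal Z_g\subset\Sigma$ with the following properties.

(i) $\mathcal Z_g=\Sigma$ if and only if $g$ is even. For a dense $G_\delta$ set of $g$ in $C^1(\T)$, and likewise in $C^\infty(\T)$, one has $\nu(\mathcal Z_g)=0$.

(ii) Every compact $K\subset\Sigma\setminus\mathcal Z_g$ has an open neighborhood $\mathcal U$ such that, for all small $\varepsilon\ne0$, the measure $\nu_{\varepsilon g}$ has a bounded density on $\mathcal U$. For almost every $x$, the operator $H_{\varepsilon g,x}$ has pure point spectrum in $\mathcal U$ with exponentially decaying eigenfunctions. Moreover $\liminf_{\varepsilon\to0}\nu_{\varepsilon g}(\mathcal U)\ge\nu(K)$.
\end{Th}

Part of this conclusion needs neither an arithmetic condition nor smallness.

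\begin{Th}\label{all}
Let $\beta$ be any irrational number and let $g\in C^1(\T)$ not be even. For all but finitely many $\varepsilon\in\R$, the measure $\nu_{\varepsilon g}$ has a nonzero absolutely continuous part. In particular $\Sigma_{\varepsilon g}$ has positive Lebesgue measure, and $L_{\varepsilon g}>0$ on a set of positive $\nu_{\varepsilon g}$-measure.
\end{Th}

\begin{req}
Consider the Fibonacci Hamiltonian with $d_\lambda>1/2$, and add the Aubry--Andr\'e term $\varepsilon\cos2\pi(x+n\beta-\varphi)$ with $\varepsilon\neq0$ small. If $2\varphi\in\Z$, most states remain critical and spread like $T^{d_\lambda}$. For any other fixed $\varphi$, localized states appear.

Two questions are not settled here. Theorem \ref{main} says nothing about the spectrum outside $\Phi(K)$. Theorem \ref{sharp} shows that Sturmian scaling is unstable below the threshold, but it does not determine the spectral type there.
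\end{req}

We use the basic theory of ergodic operators as presented in \cite{DF}, including the continuity of $N_g$ and the Thouless formula $L_g(z)=\int\log|z-E|\,d\nu_g(E)$. We also use three published results.
\begin{itemize}
\item[(F1)] Let $g=0$, let $p_n/q_n$ be the convergents of $\beta$, and let $M_n$ be the transfer matrix over the standard word of length $q_n$. The traces of $M_n$ and $M_{n-1}M_n$ are bounded, uniformly in $n$ and in $E\in\Sigma$ \cite{BIST}.
\item[(F2)] Since $\lambda\chi_I+g$ has two jumps and is otherwise continuous, $L_g(E)>0$ for Lebesgue almost every $E$ \cite{DK}.
\item[(F3)] For fixed $E$, the transfer matrices over $n$ sites have norm at most $e^{(L_g(E)+o(1))n}$, uniformly in $x$ \cite{Fur}. This applies because the potential is given by a continuous function on the uniquely ergodic Sturmian subshift.
\end{itemize}

\section{Proof of Theorem \ref{main}}

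In this section $\beta$ is of bounded type and $g$ is even. The positive constants $c,C$, and those implied by $\asymp$ and $O(\cdot)$, do not depend on the energy, the phase or the level of renormalization.

We begin with a symmetric version of the Sturmian hierarchy. Give the bond $(n-1,n)$ the coordinate
$$y\in W_0=[-\tfrac12,\tfrac12),\qquad y\equiv x+n\beta-\tfrac{1+\beta}2 \pmod 1.$$
Crossing the site $n$ changes $y$ by $s=\beta-1$ if $x+n\beta\in I$, and by $s=\beta$ otherwise. In terms of the center $\xi=y+s/2$, the potential at $n$ is $\lambda+g(\xi)$ in the first case and $g(\xi+\frac12)$ in the second. Both are even functions of $\xi$.

We construct nested windows $W_k=[-w_k/2,w_k/2)$. The bonds with $y\in W_k$ cut $\Z$ into intervals, which we call the \emph{tiles of level $k$}.

\begin{Lem}\label{tiles}
The windows can be chosen with the following properties.

(a) The first return map to $W_k$ exchanges two intervals $J_\A,J_\B$ with $|J_\A|>|J_\B|$. On $J_\omega$ it is a translation by a number $s_\omega$, and the corresponding tiles, said to be of kind $\omega$, all carry the same Sturmian word.

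(b) The tiles of level $k+1$ are $\A(\B\A)^j$ and $\A(\B\A)^{j+1}$, where $j=j_k$ is bounded. In particular all tiles are palindromes in the tiles of any lower level.

(c) The tiles of level $k$ have length $\asymp1/w_k$, and $cw_k\le w_{k+1}\le(1-c)w_k$. A pattern of $p$ tiles that occurs at all occurs among any $Cp$ consecutive tiles.
\end{Lem}

\begin{proof}
Property (a) holds for $k=0$. Assume it for $k$. Then $|s_\A|=|J_\B|$ and $|s_\B|=|J_\A|$. The interval $J_\B$ and its image lie at opposite ends of $W_k$, and we remove both to obtain $W_{k+1}$. This keeps exactly the bonds between two tiles $\A$, and $w_{k+1}=|s_\A+s_\B|$. A point of $W_{k+1}$ is moved by $s_\A$, and then repeatedly by $s_\A+s_\B$ until it returns. The return map is thus the rotation by $s_\A$ modulo $w_{k+1}$. This gives (a) for $k+1$, and (b) with $j=\lfloor|J_\B|/w_{k+1}\rfloor$.

Let $|\omega|$ be the length of a tile of kind $\omega$. Kac's formula and the bounded type condition give
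$$|\A||J_\A|+|\B||J_\B|=1,\qquad|s_\omega|\ge\frac\kappa{|\omega|},\qquad|s_\A+s_\B|\ge\frac\kappa{|\A|+|\B|}.$$
Hence $|J_\B|\ge\kappa|J_\A|$. The size estimates in (c) and the bound on $j$ follow. Finally, $p$ steps of the return map move a point by at least $cw_k/p$ modulo $w_k$. These rotations are therefore of bounded type uniformly in $k$, and their codings are uniformly linearly recurrent.
\end{proof}

A tile of kind $\omega$ starting at $y$ has \emph{center} $\xi=y+s_\omega/2$, and $|\xi|\le|J_\omega|/2$. We call this interval the domain of $\omega$.

We represent a solution of $H_{g,x}u=Eu$ at the bond $(n-1,n)$ by the vector
$$U=\frac1{\sqrt2}\binom{u(n)+u(n-1)}{u(n-1)-u(n)}.$$
The transfer matrix over the site $n$ is then
$$\frac12\begin{pmatrix}v&-2-v\\2-v&v\end{pmatrix},\qquad v=E-V(n).$$
Let $\sigma=\operatorname{diag}(1,-1)$. For $M\in SL(2,\R)$, the matrix $M^\#=\sigma M^{-1}\sigma$ is obtained by exchanging the diagonal entries of $M$. The operation $\#$ reverses products and fixes the one-site matrices.

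Let $F_\omega(\xi)=F_{k,\omega}(\xi)$ be the transfer matrix over a tile of level $k$, kind $\omega$ and center $\xi$. Since tiles are palindromes and $g$ is even,
\begin{equation}\label{sym}
F_\omega(-\xi)=F_\omega(\xi)^\# .
\end{equation}
We also have, at every level and every energy,
\begin{equation}\label{jump}
\det\Big(F_\B(\tfrac{s_\A}2)F_\A(-\tfrac{s_\B}2)-F_\A(\tfrac{s_\B}2)F_\B(-\tfrac{s_\A}2)\Big)=-\lambda^2 .
\end{equation}
The two products are the transfer matrices over $\A\B$ and $\B\A$, centered at $0$. At level $0$ all four factors involve the same value $g(\beta/2)$, and the difference is $\pm\lambda\sigma$. At the next level the two words become $\mathsf C\A\B\mathsf C$ and $\mathsf C\B\A\mathsf C$, with $\mathsf C=\A(\B\A)^j$. The difference is then multiplied on each side by a unimodular matrix, which proves (\ref{jump}).

A \emph{symmetric pair} is a pair of matrices in $SL(2,\R)$ of the form
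$$P_\omega=\begin{pmatrix}\tau_\omega&p_\omega\\p'_\omega&\tau_\omega\end{pmatrix},\qquad\omega\in\{\A,\B\}.$$
Put $\Delta=p_\A p'_\B-p'_\A p_\B$ and $\bt=(\tr P_\A,\tr P_\B,\tr P_\A P_\B)$. Then
$$P_\A P_\B-P_\B P_\A=\Delta\sigma,\qquad\mathcal I(\bt):=t_1^2+t_2^2+t_3^2-t_1t_2t_3-4=\Delta^2 .$$
The vector $\bt$ encodes $\tau_\A$, $\tau_\B$ and the Gram matrix of the vectors $(p_\omega,p'_\omega)$ for the quadratic form $pp'$. So where $\Delta\ne0$, the map $P\mapsto\bt$ is a submersion whose kernel is generated by diagonal conjugation.

The next three lemmas concern $g=0$ and an energy $E\in\Sigma$. In this case the matrices $F_{k,\omega}$ are constant, and they form a symmetric pair with $|\Delta|=\lambda$. Let $\bt_k$ be its trace vector.

\begin{Lem}\label{bounded}
There are positive diagonal matrices $G_k\in SL(2,\R)$ such that $P_{k,\omega}=G_kF_{k,\omega}G_k^{-1}$ and $G_{k+1}G_k^{-1}$ are uniformly bounded.
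\end{Lem}

\begin{proof}
Each of the words $\A,\B,\A\B$ is a primitive element of the free group on the two letters. If it has length $q$ and contains $p$ letters $\lambda$, then $|q\beta-p|\le C/q$. Hence $(q,p)$ has bounded integer coordinates in the basis $(q_{n-1},p_{n-1}),(q_n,p_n)$, where $q_n\asymp q$. By Nielsen's theorem \cite{Nie}, a primitive element is determined up to conjugacy by its image in $\Z^2$. So our word is conjugate to a word of bounded length in two consecutive standard words and their inverses. By (F1), $\bt_k$ is bounded.

It follows that the four products $p_\omega p'_{\omega'}$ are bounded, while $|\Delta|=\lambda$. Thus $\max|p_\omega|\cdot\max|p'_\omega|\asymp1$, and we choose $G_k$ to make the two maxima equal. After conjugation by $G_k$, the pair of level $k+1$ is bounded and has $|\Delta|=\lambda$. Both of its maxima are therefore $\asymp1$, so $G_{k+1}G_k^{-1}$ is bounded.
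\end{proof}

For $k\le n$, write a tile of level $n$ as a sequence $\omega_1\dots\omega_p$ of tiles of level $k$, and put
$$\Pi_j=P_{k,\omega_{j-1}}\cdots P_{k,\omega_1}G_kG_n^{-1}.$$
Given quadratic forms $R_\A,R_\B$ at level $k$, their \emph{push-forward} to this tile is $\sum_jR_{\omega_j}\circ\Pi_j$.

\begin{Lem}\label{spread}
There is $m_0$ such that, if $R_\A,R_\B\ge0$, their push-forward to each tile of level $k+m_0$ is $\asymp\max_\omega\|R_\omega\|\,|\cdot|^2$.
\end{Lem}

\begin{proof}
The upper bound is clear. Suppose the maximum is $\|R_\omega\|=1$, so that $R_\omega\ge\langle f,\cdot\rangle^2$ for a unit vector $f$. Two successive tiles of kind $\omega$ are separated by $j$ or $j+1$ tiles of the other kind $\bar\omega$, with $j$ bounded. By Lemma \ref{tiles}(c), both cases occur in every tile of level $k+m_0$ if $m_0$ is large. If the push-forward is very small on a unit vector, then $P_{\bar\omega}^jP_\omega$ and $P_{\bar\omega}^{j+1}P_\omega$ both nearly preserve the line $f^\perp$. If the lower bound failed, compactness would give a pair with $|\Delta|=\lambda$ and a common eigenvector. This is impossible, because $P_\A P_\B-P_\B P_\A$ is invertible.
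\end{proof}

Call $\sum|u(n)|^2$, summed over a tile, the \emph{mass} of the solution $u$ on that tile. It equals $Q_{k,\omega}(G_kU)$, where $U$ is taken at the left end and $Q_{k,\omega}\ge0$ is a quadratic form. These forms are push-forwards of one another. Put $D_k=\max_\omega\|Q_{k,\omega}\|$. Lemmas \ref{bounded} and \ref{spread} give, for $m_0\le k\le n$,
\begin{equation}\label{D}
Q_{k,\omega}\asymp D_k|\cdot|^2,\quad D_{k+1}\asymp D_k,\quad\frac{D_n}{D_k}\asymp\sum_j\|\Pi_j\|^2\ge c\,\frac{w_k}{w_n}.
\end{equation}
The last inequality holds because $\|\Pi_j\|\ge1$. Note also that $D_{m_0}\asymp1$.

\begin{Lem}\label{hyp}
For $k\ge m_0$, the derivative $\dot\bt_k=\partial_E\bt_k$ satisfies $|\dot\bt_k|\asymp D_k$.
\end{Lem}

\begin{proof}
Differentiate with $G_k$ held fixed, and let $\mathcal J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. Summing over the sites of a tile gives $P_\omega^{-1}\partial_EP_\omega=\mathcal JQ_{k,\omega}$, and the upper bound follows.

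If $|\dot\bt_k|/D_k$ is small, then $\partial_EP/D_k$ is close to the kernel of the submersion. That is, it is close to a multiple of $(\sigma P_\omega-P_\omega\sigma)_\omega$. A computation gives
$$\mathcal J^{-1}P_\omega^{-1}(\sigma P_\omega-P_\omega\sigma)=2\begin{pmatrix}\tau_\omega p'_\omega&p_\omega p'_\omega\\p_\omega p'_\omega&\tau_\omega p_\omega\end{pmatrix},$$
a matrix of determinant $4p_\omega p'_\omega=4(\tau_\omega^2-1)$. By (\ref{D}), these two matrices are then definite and of the same sign. After changing signs, and conjugating both by $\sigma$ if necessary, $P_\A$ and $P_\B$ have positive entries and diagonal entries larger than $1$. Then $\bt_n$ is unbounded as $n\to\infty$, a contradiction.
\end{proof}

We now return to general $g$. The perturbed operator will be described in bases that depend on the coordinate of the bond.

\begin{definition}
A \emph{frame} at level $k$ is a smooth map $h:\R\to SL(2,\R)$ with $h(-y)=\sigma h(y)\sigma$. The tile matrices at an energy $E'$ in this frame are
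$$M_\omega(\xi)=h(\xi+s_\omega/2)\,F_{k,\omega}(\xi)\,h(\xi-s_\omega/2)^{-1},$$
considered on the domain of $\omega$.

We say that $E'$ \emph{follows} $E\in\Sigma$ if, for some $m$, there is a frame at each level $k=m_0+im$, $i\ge0$, with two properties. The matrices $M_\omega$ are uniformly bounded. The mass of any solution of $H_{g,x}u=E'u$ on any tile of level $k$ is $\asymp D_k(E)|h(y)U|^2$, where $y$ and $U$ are taken at the left end.
\end{definition}

The matrices $M_\omega$ still satisfy (\ref{sym}) and (\ref{jump}). For $g=0$, every $E\in\Sigma$ follows itself, with $m=1$ and $h=G_k$.

For $t>0$ let $\ell(t)=1/w_k$, where $k\ge m_0$ is the first level with $D_k(E)\ge1/t$. By (\ref{D}),
\begin{equation}\label{ell}
c\,s^{c}\le\ell(t/s)/\ell(t)\le Cs\qquad(s\ge1,\ 0<t\le1).
\end{equation}
We write $\|u\|_p^2=\sum_{n=1}^p|u(n)|^2$.

\begin{Lem}\label{conseq}
Suppose $E'$ follows $E$. Fix $R\ge1$, and let $z=E''+it$ with $t>0$ small and $|E''-E'|\le Rt$. The following statements hold, as do their analogues on the left half-line. The constants depend on those in the definition and, for statements about $z$, on $R$.

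(a) Every solution at the energy $z$ satisfies
$$(1+c)\|u\|_p^2\le\|u\|_{2p}^2\le C\|u\|_p^2\qquad(2\le p\le\ell(t)).$$
At the energy $E'$ this holds for all $p\ge2$.

(b) The solution at $z$ that decays at $+\infty$ satisfies
$$\sum_{n>p}|u(n)|^2\le Ce^{-cp/\ell(t)}\sum_{n\ge1}|u(n)|^2.$$
Moreover $L_g(z)\asymp1/\ell(t)$.

(c) $L_g(E')=0$, and $\nu_g(E',t)\asymp1/\ell(t)$ for all $t>0$.
\end{Lem}

\begin{proof}
Consider a tile at a level $j$ that carries a frame. Let $\phi_1,\phi_2$ be the solutions at $E'$ for which $h(y)U$ are the standard basis vectors. They have Wronskian $\pm1$ and mass $O(D_j)$. The variation of constants kernel $\phi_1(n)\phi_2(n')-\phi_2(n)\phi_1(n')$ thus has Hilbert--Schmidt norm $O(D_j)$ on the tile. So replacing $E'$ by $z$ changes a solution on the tile, and the matrix $M_\omega$, by a relative error $O(|z-E'|D_j)$, provided this quantity is small.

Choose a level $k$ with $tD_k\asymp1$ such that this error is small at all levels $j\le k$. Both properties in the definition then hold at $z$ up to level $k$. In particular, adjacent tiles of such a level have comparable masses.

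For large $p\le \ell(t)$, choose a level $j\le k$ whose tiles have length $\asymp p$ and at most $p/2$. Each of $[1,p]$ and $[p+1,2p]$ contains a tile, and their union is covered by boundedly many tiles. This proves (a), which is trivial for bounded $p$.

For the decaying solution, summation by parts gives, at the first site $n_0$ of a tile of level $k$,
$$t\sum_{n\ge n_0}|u(n)|^2=|\det(\operatorname{Re}U,\operatorname{Im}U)|\le|h(y)U|^2 .$$
Since $tD_k\asymp1$, the tile carries a fixed fraction of the mass to the right of its left end. The tail therefore decreases by a fixed factor over each tile. Adjacent masses are comparable, so it decreases at most exponentially in the number of tiles. As $L_g(z)$ is the decay rate of $u$, this proves (b).

By (a), solutions at $E'$ grow at most polynomially, so $L_g(E')=0$. The Thouless formula and (b) then give, for small $t$,
$$\int\log\Big(1+\frac{t^2}{(E''-E')^2}\Big)\,d\nu_g(E'')\asymp\frac1{\ell(t)} .$$
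Hence $\nu_g(E',t)\le C/\ell(t)$, and this bound is trivial when $t$ is not small. Use it, with (\ref{ell}), on dyadic annuli. For large $s$, the region $|E''-E'|>st$ contributes at most $Cs^{-1}/\ell(t)$ to the integral, and the region $|E''-E'|<t/s$ contributes at most $Cs^{-c}\log s/\ell(t)$. Fixing $s$ large, we get $\nu_g(E',st)\ge c/\ell(t)$. With (\ref{ell}) this proves (c).
\end{proof}

In particular, for $g=0$ we have $w_k\asymp\nu(E,1/D_k)$. For $E\in K$ this gives
\begin{equation}\label{HL}
D_k\le Cw_k^{-1/d}.
\end{equation}

We come to the renormalization step. Fix $E\in\Sigma$. For a frame at level $k$ and an energy $E'$, put
$$e=\bt(M_\A(0),M_\B(0))-\bt_k,\qquad\rho=w_k^r\max_\omega[M'_\omega]_{r-1}.$$
By the implicit function theorem and compactness, there is a constant $C_1$ with the following property. Any symmetric pair $P$ close enough to $P_k$ is conjugated by some $\exp(\theta\sigma)$ to a pair within $C_1|\bt(P)-\bt_k|$ of $P_k$. Here $\theta=O(\|P-P_k\|)$ depends continuously on $P$.

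We call a frame \emph{adapted} if
$$M'_\omega(0)=0,\qquad\|M_\omega(0)-P_{k,\omega}\|\le C_1|e|.$$
On the domain of $\omega$ we then have $w_k\|M'_\omega\|\le\rho$ and $\|M_\omega(\xi)-M_\omega(0)\|\le\rho$. So if $|e|+\rho$ is small, (\ref{jump}) gives $\mathcal I(\bt_k+e)=\lambda^2+O(\rho)$, that is,
\begin{equation}\label{normal}
|\nabla\mathcal I(\bt_k)\cdot e|\le C(|e|^2+\rho).
\end{equation}
Let $\mathcal T$ be the polynomial trace map that sends the trace vector of a pair at level $k$ to that of the corresponding products at level $k+m$.

\begin{Lem}\label{step}
There is a constant $C_0$, independent of $m$, with the following property. Let $h$ be an adapted frame at level $k\ge m_0$, let $n=k+m$, and assume that $|e|+\rho$ is small enough in terms of $m$. Then there is an adapted frame $h^+$ at level $n$, depending continuously on the data, with
\begin{gather*}
e^+=D\mathcal T(\bt_k)\,e+O_m(|e|^2+\rho),\qquad\rho^+\le C_0\Big(\frac{w_n}{w_k}\Big)^r\frac{D_n}{D_k}\,\rho,\\
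h^+=\big(1+O_m(|e|+\rho)\big)G_nG_k^{-1}h\quad\text{on }W_n .
\end{gather*}
\end{Lem}

\begin{proof}
First use the frame $\Gamma h$ at level $n$, where $\Gamma=G_nG_k^{-1}$. The matrix of a tile $\omega=\omega_1\dots\omega_p$ is
$$\widetilde M_\omega(\xi)=\Gamma M_{\omega_p}(\xi+\xi_p)\cdots M_{\omega_1}(\xi+\xi_1)\Gamma^{-1},$$
where $\xi+\xi_j$ is the center of the $j$-th subtile. Therefore
$$\bt(\widetilde M(0))=\mathcal T(\bt_k+e)+O_m(\rho),\qquad w_n\|\widetilde M'_\omega\|=O_m(\rho).$$
Differentiate the product. Up to $O_m(|e|+\rho)$, the factor to the right of $M'_{\omega_j}$ is $\Pi_j$, and the factor to its left is $P_{n,\omega}\Pi_j^{-1}P_{k,\omega_j}^{-1}$. The latter has norm at most $C\|\Pi_j\|$. Both factors have Lipschitz constant $O_m(\rho/w_k)$. By (\ref{D}),
\begin{equation}\label{lin}
w_n^r[\widetilde M'_\omega]_{r-1}\le C\Big(\frac{w_n}{w_k}\Big)^r\frac{D_n}{D_k}\,\rho+O_m\big(\rho(|e|+\rho)\big).
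\end{equation}

Next we remove the linear term. By (\ref{sym}), $\widetilde M(0)$ is a symmetric pair, and each $\widetilde M'_\omega(0)$ is a multiple of $\sigma$. Let $p_\omega,p'_\omega$ be the off-diagonal entries of $\widetilde M_\omega(0)$. For $\Theta=\left(\begin{smallmatrix}0&b\\b'&0\end{smallmatrix}\right)$ we have
$$[\Theta,\widetilde M_\omega(0)]=(bp'_\omega-b'p_\omega)\sigma .$$
Hence the two conditions $[\Theta,\widetilde M_\omega(0)]=-w_n\widetilde M'_\omega(0)$ form a $2\times2$ linear system for $(b,b')$. Its determinant is $\pm\Delta$, which is close to $\pm\lambda$. So there is a unique solution, and $\Theta=O_m(\rho)$.

Multiply the frame on the left by $\exp(y\Theta/w_n)$. The result is a frame, because $\sigma\Theta\sigma=-\Theta$. The derivative of the new tile matrix is
$$e^{(\xi+s_\omega/2)\Theta/w_n}\Big(\widetilde M'_\omega(\xi)+w_n^{-1}[\Theta,\widetilde M_\omega(\xi)]\Big)e^{-(\xi-s_\omega/2)\Theta/w_n},$$
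which vanishes at $\xi=0$. This operation changes the value at $0$ by $O_m(\rho)$, and it increases the left side of (\ref{lin}) by at most $O_m(\rho^2)$.

Finally, apply the diagonal conjugation described before the lemma. It preserves traces, and it multiplies the seminorm by $1+O_m(|e|+\rho)$. The frame is now adapted. Since $(w_n/w_k)^rD_n/D_k$ is bounded below in terms of $m$, the quadratic errors can be absorbed into $C_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume $g\ne0$. Let $E\in K$, $\delta=\|g\|_r^{1/2}$ and $k_i=m_0+im$, where $m$ is chosen below.

\emph{Step 1: the linearized trace map.} The points $\bt_k$ lie in a compact part of the smooth surface $\mathcal I=\lambda^2$. The map $\mathcal T$ is a composition of permutations and of maps $(t_1,t_2,t_3)\mapsto(t_1,t_3,t_1t_3-t_2)$. It preserves $\mathcal I$ and volume, hence also the area on the surface weighted by $1/|\nabla\mathcal I|$. Its Jacobian on the surface at $\bt_{k_i}$ is therefore bounded independently of $m$.

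At $\bt_{k_i}$ we use the orthonormal basis formed by the direction of $\dot\bt_{k_i}$, a second tangent vector, and the normal. Since $D\mathcal T\,\dot\bt_{k_i}=\dot\bt_{k_{i+1}}$, the restriction of $D\mathcal T$ to the tangent plane is triangular. By Lemma \ref{hyp} and (\ref{D}), its diagonal entries satisfy
$$\gamma_i\ge c\,w_{k_i}/w_{k_{i+1}},\qquad|\gamma_i\gamma_i'|\le C .$$
Fix $m$ so large that, for all $i$,
$$\gamma_i\ge2,\qquad|\gamma'_i|\le\tfrac14,\qquad C_0(w_{k_{i+1}}/w_{k_i})^{r-1/d}\le\tfrac12 .$$
The last condition can be met because $d>1/r$. From now on constants may depend on $m$.

\emph{Step 2: choice of the energy.} Let $|E'-E|\le C\delta$. Start from the constant frame $G_{m_0}$ and apply the two corrections from the proof of Lemma \ref{step}. This gives an adapted frame $h_0=(1+O(\delta))G_{m_0}$ at level $m_0$, with
$$\rho_0=O(\delta^2),\qquad e_0=(E'-E)\,\dot\bt_{m_0}+O(\delta^2).$$
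Iterate Lemma \ref{step} as long as it applies, obtaining $h_i,e_i,\rho_i$ at level $k_i$. The bounds on $\rho^+$ telescope, and (\ref{HL}) gives
\begin{equation}\label{rho}
\rho_i\le C\,C_0^i\,w_{k_i}^rD_{k_i}\,\delta^2\le C2^{-i}\delta^2 .
\end{equation}
Write $e_i=(X_i,Y_i,Z_i)$ in the basis of Step 1. Lemma \ref{step} and (\ref{normal}) give
\begin{align*}
|X_{i+1}-\gamma_iX_i|&\le C(|Y_i|+|e_i|^2+\rho_i),\\
|Y_{i+1}|&\le\tfrac14|Y_i|+C(|e_i|^2+\rho_i),\\
|Z_i|&\le C(|e_i|^2+\rho_i).
\end{align*}
We claim that, for small $\delta$, there are nested compact intervals $\mathcal E_i$ of energies $E'$ on which
$$|X_i|\le2^{-i}\delta,\qquad|Y_i|,|Z_i|\le2^{-i}\delta^{3/2},$$
and at whose endpoints $X_i$ takes the values $\pm2^{-i}\delta$. For $i=0$ this follows from the formula for $e_0$. Assume it for $i$. Then Lemma \ref{step} applies on $\mathcal E_i$, and the bounds for $Y_{i+1},Z_{i+1}$ hold there by (\ref{rho}). At the endpoints of $\mathcal E_i$, the continuous function $X_{i+1}$ has opposite signs and modulus larger than $2^{-i-1}\delta$. The intermediate value theorem gives $\mathcal E_{i+1}$.

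Choose $\Phi(E)=E'$ in the intersection of these intervals. At this energy, uniformly on the domains and windows,
\begin{equation}\label{conv}
M_{i,\omega}=P_{k_i,\omega}+O(2^{-i}\delta),\qquad h_{i+1}=(1+O(2^{-i}\delta))\,G_{k_{i+1}}G_{k_i}^{-1}h_i .
\end{equation}

\emph{Step 3: the density of states.} Express the mass on a tile of level $k_i$ as a quadratic form in $h_i(y)U$. By (\ref{conv}), these forms obey the same push-forward rule as the $Q_{k_i,\omega}$, with $\Pi_j$ replaced by $\Pi_j(1+O(2^{-i}\delta))$. Since $Q_{k_i,\omega}\asymp D_{k_i}|\cdot|^2$, each step changes the ratio of perturbed to unperturbed forms by a factor $1+O(2^{-i}\delta)$. The product of these factors converges. So $E'$ follows $E$, with uniform constants, and Lemma \ref{conseq}(c) gives
$$\nu_g(E',t)\asymp1/\ell(t)\asymp\nu(E,t).$$
In particular $E'\in\Sigma_g$.

To compare $N_g(E')$ with $N(E)$, lift the one-site matrices, continuously in $v$, to the universal cover of $SL(2,\R)$. Lift the $G_k$ and the frames as products of exponentials. Then the lift of $M_{i,\omega}P_{k_i,\omega}^{-1}$ is within $O(2^{-i}\delta)$ of the identity. Indeed, this is true for $i=0$. If it is true for $i$, the lift at stage $i+1$ is still close to the identity, so it obeys the same bound (\ref{conv}) as its projection.

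The translation number is a quasimorphism on the cover. Hence the lifted transfer matrices of the two operators over the same $p$ tiles of level $k_i$ have translation numbers that differ by $O(p)+O_i(1)$. By oscillation theory, the translation number per site converges to a fixed nonconstant affine function of the integrated density of states. Thus $|N_g(E')-N(E)|\le Cw_{k_i}$ for every $i$, which proves (i).

\emph{Step 4: spectral type.} By (i), $\Phi(K)$ is the compact set $\Sigma_g\cap N_g^{-1}(N(K))$ with at most countably many gap endpoints removed. So it is Borel, and its $\nu_g$-measure is $\nu(K)$. By Lemma \ref{conseq}(c), $L_g$ vanishes on it, so it has Lebesgue measure zero by (F2). By Lemma \ref{conseq}(a), it contains no eigenvalue of any $H_{g,x}$. This proves (ii).

\emph{Step 5: transport.} Let $\mathcal G(n,z)=\langle\delta_n,(H_{g,x}-z)^{-1}\delta_0\rangle$. Parseval's formula reads
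$$a(n,T)=\frac1{\pi T}\int_\R|\mathcal G(n,E''+i/T)|^2\,dE''.$$
By Egorov's theorem we may assume that $S$ is compact and that the limit defining the local dimension is uniform on $S$. Then $\ell(1/T)=T^{\alpha+o(1)}$, uniformly for the energies $E$ with $\Phi(E)\in S$.

Fix $R\ge1$ and let $\operatorname{dist}(E'',S)\le R/T$. On each half-line, $\mathcal G(\cdot,E''+i/T)$ is the decaying solution. By Lemma \ref{conseq}(a) and (b), all but a fraction $o(1)$ of its squared norm lies in $T^{\alpha-\eta}\le|n|\le T^{\alpha+\eta}$, uniformly in $E''$. Here the value at $n=0$ is controlled by the values at $n=1,2$. The squared norm equals $T\operatorname{Im}\mathcal G(0,E''+i/T)$, and
$$\frac1\pi\int_{\operatorname{dist}(E'',S)\le R/T}\operatorname{Im}\mathcal G(0,E''+i/T)\,dE''\ge\frac2\pi(\arctan R)\,\mu_{g,x}(S).$$
Letting $T\to\infty$ and then $R\to\infty$ proves (iii).
\end{proof}

\section{A counter-example below the threshold}

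The idea is to add a potential that varies slowly along $\Z$. On blocks of moderate length it acts as a constant shift of the energy, and so it smears out the density of states.

\begin{proof}[Proof of Theorem \ref{sharp}]
Let $f$ be the even $1$-periodic function with
$$f(0)=0,\qquad f'(x)=\operatorname{sgn}(\sin2\pi x)\,|\sin2\pi x|^{r-1}.$$
Then $\|f\|_r<\infty$ and $|f|,|f'|\le1$. For every interval $J$, the set $\{x\in\T:f(x)\in J\}$ has measure at most $C|J|^{1/r}$.

Choose $r'>r$ with $d<1/r'$, and then $\eta>0$ with $(1+\eta)d<1/r'-\eta$. For a denominator $q$ of a convergent of $\beta$, put
$$b=q^{-r'},\qquad g(x)=bf(qx),\qquad t=b^{1+\eta},\qquad p=\lfloor qb^\eta\rfloor .$$
Then $\|g\|_r\to0$ as $q\to\infty$. Since $\operatorname{dist}(q\beta,\Z)\le1/q$, we have
$$|g(x+n\beta)-bf(qx)|\le t\qquad(1\le n\le p).$$
Cutting one bond is a perturbation of rank two. So the density of states of any interval differs by $O(1/p)$ from the phase average of the normalized eigenvalue count on $[1,p]$.

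The Sturmian word on $[1,p]$ is constant on each of $p+1$ arcs. These arcs have length at least $\kappa/p$, which exceeds $1/q$ for large $q$. Let $E_j$ be an eigenvalue of the unperturbed block on one of these arcs, and let $E'\in\R$. The proportion of phases in the arc with $|E_j+bf(qx)-E'|\le2t$ is at most $C(t/b)^{1/r}$. It is zero unless $|E_j-E'|\le2b$. Also $\nu(E',2b)\le\nu_g(E',3b)$, because $\|g\|_\infty\le b$. Therefore
$$\nu_g(E',t)\le Cb^{\eta/r}\,\nu_g(E',3b)+Cb^{1/r'-\eta}.$$
Suppose that, along a sequence of $q$, there were energies $E'$ with $\nu_g(E',\cdot)$ within a bounded factor of $\nu(E,\cdot)$. We would obtain
$$b^{(1+\eta)d+o(1)}\le b^{d+\eta/r+o(1)}+Cb^{1/r'-\eta}.$$
This is false for small $b$, by the choice of $\eta$ and since $d<1/r$.
\end{proof}

\section{Localization for perturbations that are not even}

We first show that the moments of the Sturmian operator detect any lack of symmetry. The following lemma holds for every irrational $\beta$.

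\begin{Lem}\label{moments}
A function $g\in C^1(\T)$ is even if and only if
$$\int_\T g'(x)\langle\delta_0,H_{0,x}^j\delta_0\rangle\,dx=0\quad\text{for all }j\ge0 .$$
\end{Lem}

\begin{proof}
Up to finitely many points, $x\mapsto\langle\delta_0,H_{0,x}^j\delta_0\rangle$ is an even step function. So the condition is necessary.

We have $\langle\delta_0,H_{0,x}\delta_0\rangle=V(0)$. For $j\ge1$, the moment $\langle\delta_0,H_{0,x}^{2j+1}\delta_0\rangle$ is $V(j)+V(-j)$ plus a function of the $V(n)$ with $|n|<j$. Thus its jumps lie at the points $\pm(i+\frac12)\beta$, $0\le i\le j$, and the jumps with $i=j$ are nonzero. By induction, the moments span all even step functions with jumps in $\beta/2+\beta\Z$. These are dense among even functions in $L^2(\T)$. So the condition forces $g'$ to be odd.
\end{proof}

\begin{proof}[Proof of Theorem \ref{all}]
Let $H_p(x)$ be the restriction of $H_{\varepsilon g,x}$ to $[1,p]$, and let $R\ge\sup_x\|H_{\varepsilon g,x}\|$. As $x$ runs around $\T$, this matrix has $p+1$ jumps. Each jump exchanges two adjacent Sturmian letters, or changes one letter at an end. It has at most one positive and one negative eigenvalue, so it changes the eigenvalue counting function by at most $1$.

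For a polynomial $\phi$, the jumps of $\tr\phi(H_p(x))$ are therefore at most $\int_{-R}^R|\phi'|$. Between jumps, its derivative is
$$\varepsilon\sum_{n=1}^pg'(x+n\beta)\langle\delta_n,\phi'(H_p(x))\delta_n\rangle .$$
Integrate over $\T$, divide by $p$, and let $p\to\infty$. We get
$$\Big|\varepsilon\int\phi'\,d\varsigma\Big|\le\int_{-R}^R|\phi'|\,dE,\qquad\text{where }\varsigma=\int g'(x)\,\mu_{\varepsilon g,x}\,dx .$$
So for $\varepsilon\ne0$ the signed measure $\varsigma$ is absolutely continuous. Clearly $|\varsigma|\le\|g'\|_\infty\nu_{\varepsilon g}$. The moments of $\varsigma$ are polynomials in $\varepsilon$, and by Lemma \ref{moments} one of them is nonzero at $\varepsilon=0$. Hence $\varsigma\ne0$ for all but finitely many $\varepsilon$. This proves the first assertion, and the others follow from it and (F2).
\end{proof}

From now on $\beta$ is of bounded type. We use the tiles of Section 3 and its results for $g=0$. The next lemma describes how the mass of a Sturmian solution is distributed among the phases.

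\begin{Lem}\label{mE}
For each $E\in\Sigma$ there is a probability measure $m_E$ on $\T$ such that, for $\psi\in C(\T)$,
\begin{equation}\label{ratio}
\frac{\sum_{n\in\text{tile}}\psi(x+n\beta)|u(n)|^2}{\sum_{n\in\text{tile}}|u(n)|^2}\longrightarrow m_E(\psi)
\end{equation}
as the level of the tile tends to infinity. The convergence is uniform in $E$, in $x$, in the tile, and in the nonzero solution $u$ of $H_{0,x}u=Eu$. The function $E\mapsto m_E(\psi)$ is continuous, and for polynomials $\phi$,
\begin{equation}\label{disint}
\int\phi(E)\,m_E(\psi)\,d\nu(E)=\int_\T\psi(x)\langle\delta_0,\phi(H_{0,x})\delta_0\rangle\,dx .
\end{equation}
If $E\notin\{0,\lambda\}$, then $m_E$ is not Lebesgue measure.
\end{Lem}

\begin{proof}
By uniform approximation, it is enough to prove convergence when $\psi(x+n\beta)$ depends on a fixed finite piece of the Sturmian word around $n$. All tiles of a high level begin and end with the same long word. So for large $k$ the numerator in (\ref{ratio}) is a quadratic form $Q^\psi_{k,\omega}$ that depends only on the kind of the tile. These forms are push-forwards of one another.

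Let $[\gamma^-_k,\gamma^+_k]$ be the smallest interval with
$$\gamma^-_kQ_{k,\omega}\le Q^\psi_{k,\omega}\le\gamma^+_kQ_{k,\omega}\qquad(\omega=\A,\B).$$
These intervals are nested. The nonnegative forms $Q^\psi_k-\gamma^-_kQ_k$ and $\gamma^+_kQ_k-Q^\psi_k$ add up to $(\gamma_k^+-\gamma_k^-)Q_k$. So one of them has norm at least $(\gamma_k^+-\gamma_k^-)D_k/2$ for some $\omega$. By Lemma \ref{spread}, its push-forward is at least $c(\gamma_k^+-\gamma_k^-)Q_{k+m_0}$. The interval thus shrinks by a factor $1-c$ every $m_0$ levels. This proves uniform convergence, and continuity in $E$ follows.

To prove (\ref{disint}), extend $E\mapsto m_E(\psi)$ continuously to $\R$. Given $\eta>0$, fix a level at which the ratio in (\ref{ratio}) is within $\eta$ of $m_E(\psi)$ for all $E\in\Sigma$. It is then within $2\eta$ for $E$ in a neighborhood of $\Sigma$. Restrict $H_{0,x}$ to a long interval made of tiles of this level. All but a vanishing fraction of its eigenvalues $E_j$ lie in that neighborhood, and for these the normalized eigenvectors satisfy $|\langle u_j,\psi u_j\rangle-m_{E_j}(\psi)|\le2\eta$. Computing the normalized trace of $\psi\,\phi(H)$ in the eigenbasis and in the standard basis gives (\ref{disint}).

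Finally let $E\notin\{0,\lambda\}$, put $v_n=E-V(n)$, and let $u_n=u(n)$ be a real solution. The equation gives
$$u_n(u_{n+1}+u_{n-1})=v_nu_n^2,\qquad u_n(u_{n+1}-u_{n-1})=(u_{n+1}^2-u_{n-1}^2)/v_n .$$
Hence
$$v_{n+1}u_{n+1}^2-v_nu_n^2=\frac{u_{n+2}^2-u_n^2}{v_{n+1}}+\frac{u_{n+1}^2-u_{n-1}^2}{v_n}.$$
Sum this over the sites of a large tile where $V(n)=0$ and $V(n+1)=\lambda$, and divide by the mass of the tile. These sites correspond to an arc $J$ of phases, and boundary terms are negligible by Lemma \ref{conseq}(a). If $m_E$ were Lebesgue measure, (\ref{ratio}) would extend to indicators of arcs. The left side would then tend to $-\lambda|J|$ and the right side to $0$, a contradiction.
\end{proof}

We define
$$\mathcal Z_g=\{E\in\Sigma:\ m_E(g')=0\}.$$

\begin{proof}[Proof of Theorem \ref{loc}(i)]
The first assertion follows from (\ref{disint}), Lemma \ref{moments} and the continuity of $m_E(g')$.

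For $\delta>0$, the set $\{g:\nu(\mathcal Z_g)<\delta\}$ is open, because $m_E(g')$ is jointly continuous in $(E,g)$. To see that it is dense, take a compact $K\subset\Sigma\setminus\{0,\lambda\}$ with $\nu(K)>1-\delta$. By Lemma \ref{mE} and compactness, there are trigonometric polynomials $g_1,\dots,g_p$ such that the functions $m_E(g_j')$ have no common zero on $K$. By Fubini's theorem, for almost every $(s_1,\dots,s_p)$, the function $m_E(g'+\sum s_jg_j')$ is nonzero $\nu$-almost everywhere on $K$. Baire's theorem completes the proof.
\end{proof}

We turn to part (ii). Its last assertion follows from the weak convergence $\nu_{\varepsilon g}\to\nu$. For the rest, it is enough to work near one energy $E_0\in\Sigma\setminus\mathcal Z_g$.

By Lemma \ref{mE} and continuity, there are a level $k$, an open interval $\mathcal U\ni E_0$ and $b>0$ with the following property. For all small $\varepsilon$, all $E\in\mathcal U$ and all nonzero solutions of $H_{\varepsilon g,x}u=Eu$, the ratio in (\ref{ratio}) with $\psi=g'$, on any tile of level $k$, has the sign of $m_{E_0}(g')$ and modulus at least $b$. Fix such an $\varepsilon\ne0$. From now on constants may depend on $k$ and $\varepsilon$. A \emph{block} is the restriction of $H_{\varepsilon g,x}$ to an interval of $\Z$.

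\begin{Lem}\label{count}
The measure $\nu_{\varepsilon g}$ has a bounded density on $\mathcal U$. Moreover, the following holds uniformly in $x$ and for $E$ in compact subsets of $\mathcal U$. Let $\mathcal D\subset\Z$ be an interval of large length $\ell$, and let $t=c/\ell$ with $c$ small enough.

(a) The block on $\mathcal D$ has at most five eigenvalues in $[E-t,E+t]$.

(b) There is no two-dimensional space of vectors $\varphi$ supported in $\mathcal D$ on which $\|(H_{\varepsilon g,x}-E)\varphi\|\le t\|\varphi\|$.
\end{Lem}

\begin{proof}
Let $\widehat H_p(x)$ be the block on the union of the tiles of level $k$ contained in $[1,p]$. It is $C^1$ in $x$ outside the set
$$\mathcal S_p=\{\beta/2+j\beta:\ -p-C\le j\le C\}.$$
By first order perturbation theory and the choice of $k$, its eigenvalues in $\mathcal U$ all move in the same direction, with speed at least $b|\varepsilon|$.

At all but $C$ points of $\mathcal S_p$ the underlying interval does not change, and the counting function jumps by at most $1$, as in the proof of Theorem \ref{all}. At the remaining points it jumps by at most $C$. The counting function is periodic in $x$. Hence, as $x$ runs through $\T\setminus\mathcal S_p$,
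\begin{equation}\label{cross}
\text{each energy in $\mathcal U$ is crossed by eigenvalues at most $p+C$ times.}
\end{equation}
The average number of eigenvalues in an interval $J\subset\mathcal U$ is thus at most $(p+C)|J|/(b|\varepsilon|)$. Letting $p\to\infty$ gives $\nu_{\varepsilon g}(J)\le|J|/(b|\varepsilon|)$.

Suppose that (a) or (b) fails. We may take $\mathcal D=[1,\ell]$. Put $p=4\ell$. For $C\le j\le3\ell-C$, the block $\widehat H_p(x-j\beta)$ contains a translate of the block on $\mathcal D$. So it has at least two eigenvalues in $[E-t,E+t]$. In case (a) this is because cutting two bonds changes the number of eigenvalues in an interval by at most four.

The points $\beta/2+i\beta$ with $|i|\le8\ell$ are $\kappa/(16\ell)$-separated. So there is an arc of length $\kappa/(100\ell)$, with $x$ as an endpoint, on which the Sturmian word on $[-7\ell,7\ell]$ is constant. If $x$ is itself one of these points, we take the arc to its right. The translates of this arc by $-j\beta$ are disjoint, and their interiors avoid $\mathcal S_p$. If $c$ is small, then along each translate both eigenvalues cross the same one of the energies $E\pm2t$, independently of $j$. This gives $6\ell-O(1)$ crossings, whereas (\ref{cross}) allows only $4\ell+O(1)$.
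\end{proof}

\begin{proof}[Proof of Theorem \ref{loc}(ii)]
By Lemma \ref{count} and (F2), the zeros of $L_{\varepsilon g}$ in $\mathcal U$ form a $\nu_{\varepsilon g}$-null set. For almost every $x$ this set is null for all spectral measures of $H=H_{\varepsilon g,x}$. By Shnol's theorem, it suffices to prove the following: if $E\in\mathcal U$ and $L=L_{\varepsilon g}(E)>0$, then every polynomially bounded solution $u$ of $Hu=Eu$ decays exponentially.

Call a site $n$ \emph{$\ell$-resonant} if some unit vector $\varphi$ supported in $\mathcal D=[n-\ell,n+\ell]$ satisfies $\|(H-E)\varphi\|\le3\ell^{-2}$. We claim that for large $\ell$, a site that is not $\ell$-resonant satisfies
\begin{equation}\label{reg}
|u(n)|\le e^{-L\ell/2}\max_{|n'-n|\le\ell+1}|u(n')| .
\end{equation}

Let $H_{\mathcal D}$ be the block on $\mathcal D$, with eigenvalues $E_j$. Put $\widetilde H=H_{\mathcal D}-i\pi$, where $\pi$ is the projection onto the two end sites. Suppose $\|(\widetilde H-E)\varphi\|\le\ell^{-4}$ for a unit vector $\varphi$. Taking imaginary parts gives $\|\pi\varphi\|\le\ell^{-2}$, so $n$ is resonant. For a nonresonant site, all singular values of $\widetilde H-E$ therefore exceed $\ell^{-4}$. Since $\pi$ has rank two, interlacing of singular values gives
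$$|\det(\widetilde H-E)|\ge c\,\ell^{-8}\prod_j\max(|E_j-E|,\ell^{-4}).$$
By unique ergodicity, the normalized counting measures of the $E_j$ converge weakly to $\nu_{\varepsilon g}$, uniformly in $n$. By Lemma \ref{count}(a), at most $C(1+\ell t)$ of them lie within a small distance $t$ of $E$. The eigenvalues within distance $\eta$ of $E$ thus contribute $O(\log\ell+\ell\eta|\log\eta|)$ to the logarithm of the product. The Thouless formula now gives
$$|\det(\widetilde H-E)|\ge e^{(2L-o(1))\ell}.$$
By Cramer's rule and (F3), the entries $(\widetilde H-E)^{-1}(n,n\pm\ell)$ have modulus at most $e^{-(L-o(1))\ell}$. The vector $(\widetilde H-E)(u|_{\mathcal D})$ is supported on the two end sites, and it is bounded by the values of $u$ at $n\pm\ell$ and $n\pm(\ell+1)$. This proves (\ref{reg}).

Choose $n_0$ with $u(n_0)\ne0$. By (\ref{reg}) and the polynomial bound, $n_0$ is $\ell$-resonant for all large $\ell$. Let $|n|$ be large and $\ell=\lfloor|n|/4\rfloor$. If $n$ were also $\ell$-resonant, the two vectors $\varphi$ would have well separated supports inside an interval of length $2|n|$. Their span would contradict Lemma \ref{count}(b). So (\ref{reg}) holds at $n$, and $u$ decays exponentially.
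\end{proof}

\end{document}
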